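\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Stable blow-up for the Zakharov system]{On stability of finite time blow-up for the two-dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the initial value problem for the Zakharov system
$$
iu_t+\Delta u=nu,\qquad n_{tt}-\Delta n=\Delta|u|^2
$$
on $\R^2$, in the energy space and without symmetry assumptions. We prove that, for masses slightly above that of the ground state, finite time blow-up is always stable: the data that lead to it form an open set. In particular, the self-similar collapse of Glangetas and Merle persists under arbitrary small perturbations. We also determine the blow-up exponent up to a small error and give an energy criterion for blow-up. The proofs rest on a virial identity whose weighted nonlinear term is estimated separately on a moving ball and on its complement.
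\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem (IVP) for the Zakharov system
\begin{equation}\label{Z}
\left\{\begin{array}{ll}
i\partial_tu+\Delta u=nu, & t\in\R,\ x\in\R^2,\\
\partial_tn+\dv v=0,\quad \partial_tv+\nabla(n+|u|^2)=0,&\\
(u,n,v)(0)=U_0,&
\end{array}\right.
\end{equation}
where $u$ is complex-valued, $n$ is real-valued and $v$ is a real vector field. We write $U=(u,n,v)$ and work in the energy space
$$
\X=\{U\in H^1(\R^2)\times L^2(\R^2)\times L^2(\R^2;\R^2):\ \operatorname{curl}v=0\}.
$$

Zakharov \cite{ZAK} introduced this model for Langmuir waves in a plasma, with $u$ the envelope of the electric field and $n$ the fluctuation of the ion density. He predicted that the field digs a cavity in the density and collapses with it. For this mechanism to be observable, it has to survive perturbations of the data.

The flow conserves the mass, the energy and the momentum,
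\begin{gather*}
M=\int|u|^2,\qquad H=\int|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2,\\
\PP=\int \operatorname{Im}(\bar u\nabla u)+nv .
\end{gather*}
Unlike the cubic Schr\"odinger equation (NLS), the system has neither a scaling nor a Galilean symmetry.

The IVP \eqref{Z} is locally well-posed in $\X$, by Bourgain-Colliander \cite{BC} and Ginibre-Tsutsumi-Velo \cite{GTV}. We denote by $T=T(U_0)\in(0,\infty]$ the forward time of existence. Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$ in $H^1(\R^2)$, and set $M_Q=\|Q\|_{L^2}^2$. The next statement collects what is known about blow-up.

\begin{theorem}\label{KNOWN}
The following hold for the IVP \eqref{Z}.
\begin{enumerate}
\item If $M\le M_Q$, then $T=\infty$ $($Added-Added \cite{AA}, Glangetas-Merle \cite{GM2}$)$.
\item For $T>0$ and all large $\omega$ there is a radial solution in $\X$ with
\begin{equation}\label{SS}
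u=\tfrac{\omega}{T-t}\,e^{i\frac{4\omega^2-|x|^2}{4(T-t)}}P_\omega\big(\tfrac{\omega x}{T-t}\big),\qquad n=\big(\tfrac{\omega}{T-t}\big)^2N_\omega\big(\tfrac{\omega x}{T-t}\big),
\end{equation}
and $(P_\omega,N_\omega)\to(Q,-Q^2)$ in $H^1\times L^2$ as $\omega\to\infty$ $($Glangetas-Merle \cite{GM1}$)$.
\item If $T<\infty$, then $\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-1}$ near $T$ $($Merle \cite{MRATE}$)$.
\item Radial solutions with $H<0$ blow up in finite or infinite time $($Merle \cite{MVIR}$)$, and in fact in finite time $($Liu \cite{LIU}$)$.
\end{enumerate}
\end{theorem}

Numerical simulations, see Landman-Papanicolaou-Sulem-Sulem-Wang \cite{LPSSW}, suggest that the collapse \eqref{SS} is stable. However, the blow-up solutions in (2) and (4) are radial. As far as we know, it has remained open whether any blow-up solution of \eqref{Z} is stable in $\X$, and no upper bound on the blow-up rate was known without symmetry. We settle the stability problem for masses close to $M_Q$. Our results fall into two parts.

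The first part deals with arbitrary blow-up solutions, whatever the sign of their energy.

\begin{theorem}\label{STAB}
There exists $\kappa_0>0$ such that the set
$$
\mathcal B=\{U_0\in\X:\ M<(1+\kappa_0)M_Q,\ T(U_0)<\infty\}
$$
is open in $\X$. For each $U_0\in\mathcal B$ there is exactly one point $x_*\in\R^2$ such that
\begin{equation}\label{POINT}
\liminf_{t\to T}\int_{|x-x_*|<r}|u(t,x)|^2dx\ge\tfrac34M_Q\quad\text{for all }r>0.
\end{equation}
Moreover, $T$ and $x_*$ are continuous functions on $\mathcal B$.
\end{theorem}

\begin{remark}
The analogous statement for the NLS is false. There the log-log regime is stable $($Merle-Rapha\"el \cite{MR}, Rapha\"el \cite{RAP}$)$, but the pseudo-conformal blow-up, which has the same rate as \eqref{SS}, is not $($see Merle-Rapha\"el-Szeftel \cite{MRS}$)$.
\end{remark}

\begin{theorem}\label{RATE}
For every $\gamma>0$ there exists $\kappa_\gamma\in(0,\kappa_0]$ with the following property. If $M<(1+\kappa_\gamma)M_Q$ and $T<\infty$, then for $t$ close to $T$
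$$
(T-t)^{-1}\le\|\nabla u(t)\|_{L^2}\le(T-t)^{-1-\gamma}.
$$
\end{theorem}

The lower bound is Merle's, and the upper bound is the new part. Since the mass of \eqref{SS} tends to $M_Q$ as $\omega\to\infty$, the two theorems have the following consequence.

\begin{corollary}
Let $\gamma>0$ and let $\omega$ be large enough. All data in some $\X$-neighborhood of the initial value of \eqref{SS} blow up in finite time, with the bounds of Theorem \ref{RATE}. The blow-up time and point tend to $T$ and $0$ as the perturbation tends to zero.
\end{corollary}

The second part gives a criterion in terms of the conserved quantities.

\begin{theorem}\label{NEG}
There exists $C_0>0$ such that the following hold whenever $U_0\in\X$, $M<(1+\kappa_0)M_Q$ and $H<0$.
\begin{itemize}
\item[(i)] If $H\le-C_0(M-M_Q)$, the solution blows up in finite time in both time directions.
\item[(ii)] In all cases, either $T<\infty$ or $\sup_{t\ge0}\|U(t)\|_{\X}<\infty$. Thus blow-up in infinite time does not occur.
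\end{itemize}
\end{theorem}

\begin{remark}
Take $u_0=(1+\epsilon)^{1/2}\mu^{-1}Q(x/\mu)$, $n_0=-|u_0|^2$ and $v_0=0$. Then $H=-\epsilon(1+\epsilon)\mu^{-2}M_Q$, so $(i)$ applies for all $0<\epsilon<\kappa_0$ and $\mu^2\le1/C_0$.
\end{remark}

\begin{remark}
We do not prove that every negative energy solution blows up. Large masses are not treated, and in the range $-C_0(M-M_Q)<H<0$ we do not exclude bounded global solutions. The stability we obtain concerns the occurrence, time, place and approximate rate of the collapse. We do not claim convergence to a profile.
\end{remark}

One step of the proof resembles a device used by Guzm\'an \cite{GUZ} for the inhomogeneous NLS. He estimates the weighted nonlinearity $|x|^{-b}|u|^\alpha u$ separately on a ball, where the exact behavior of the weight matters, and on its complement, where the weight is harmless. When Merle's virial identity \cite{MVIR} is localized at radius $R$ around a point $c$, the dangerous term is also a weighted nonlinearity, namely $wn|u|^2$ with $w\approx\min\{|x-c|^2/R^2,1\}$. We split it along a ball that follows the cavity. On the ball, the zero of $w$ compensates the concentration and the leading contribution cancels. Outside there is little mass, and a Sobolev inequality in the spirit of Ogawa-Tsutsumi \cite{OT} takes the place of the Strichartz estimates of \cite{GUZ}.

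Multipliers of this kind were used for radial solutions by Nguyen-Dinh \cite{ND} and Liu \cite{LIU}, and we claim no novelty for letting their radius vary. What replaces the symmetry here is the choice of the center. We define it by a modulation argument, as in \cite{MR}, but applied to $n$ instead of $u$. It then moves slowly, and the main term produced by its motion has a favorable sign.

Section 2 fixes the notation and gathers some basic estimates. Section 3 contains the localized virial estimate. In Section 4 we derive a blow-up criterion and prove Theorems \ref{STAB}, \ref{RATE} and \ref{NEG}.

\section{Notation and preliminaries}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the real inner product of $L^2(\R^2)$, and $B^C=\R^2\setminus B$. The letter $C$ and the symbol $O(\cdot)$ always refer to absolute constants. For $U\in\X$ we set
\begin{gather*}
\rho=|u|^2,\qquad j=\operatorname{Im}(\bar u\nabla u),\qquad p=j+nv,\qquad K=\|\nabla u\|^2,\\
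\epsilon=\max\{M/M_Q-1,0\},\qquad H_+=\max\{H,0\}.
\end{gather*}
All states considered have $M\le2M_Q$. Recall that $Q$ and $\nabla Q$ decay exponentially and that $\|\nabla Q\|^2=\frac12\|Q\|_{L^4}^4=M_Q$.

\begin{lemma}\textbf{(Local theory)}\label{LWP}
For $U_0\in\X$ there is a maximal solution $U\in C([0,T);\X)$, which conserves $M$, $H$ and $\PP$. If $T<\infty$, then $\|U(t)\|_\X\to\infty$ as $t\to T$. If $t_0<T$, then data close to $U_0$ give solutions on $[0,t_0]$, which depend continuously on the data in $C([0,t_0];\X)$. Higher Sobolev regularity is preserved on $[0,T)$.
\end{lemma}
\begin{proof}
See \cite{BC} and \cite{GTV}, where the unknown is $(u,n,\partial_tn)\in H^1\times L^2\times H^{-1}$. The formula $v(t)=v(0)-\nabla\int_0^t(n+\rho)$ controls the low frequencies of $v$, and $\dv v=-\partial_tn$ controls the high ones.
\end{proof}

\begin{lemma}\textbf{(Ground state)}\label{GS}
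\begin{itemize}
\item[(i)] For $f\in H^1$ we have $\frac12\|f\|_{L^4}^4\le M_Q^{-1}\|f\|^2\|\nabla f\|^2$.
\item[(ii)] For each $\delta>0$ there is $\kappa>0$ such that, if
$$
\|f\|^2\le(1+\kappa)M_Q,\qquad\|\nabla f\|^2=M_Q,\qquad\|\nabla f\|^2-\tfrac12\|f\|^4_{L^4}\le\kappa M_Q,
$$
then $\|e^{i\theta}f(x_0+\cdot)-Q\|_{H^1}\le\delta$ for some $\theta\in\R$ and $x_0\in\R^2$.
\end{itemize}
\end{lemma}
\begin{proof}
See Weinstein \cite{W1} for (i). Item (ii) is the compactness of optimizing sequences in (i); see \cite{W2} and \cite{MR}.
\end{proof}

Since $|\nabla u|^2=|\nabla|u||^2+|j|^2/\rho$ where $u\neq0$, we can write
$$
H=\Big(\|\nabla|u|\|^2-\tfrac12\|u\|_{L^4}^4\Big)+\int_{u\neq0}\frac{|j|^2}{\rho}+\tfrac12\|n+\rho\|^2+\tfrac12\|v\|^2 .
$$
Applying (i) to $|u|$ and using the Cauchy-Schwarz inequality, we get
\begin{equation}\label{COER}
\|j\|_{L^1}^2+\|n+\rho\|^2+\|v\|^2\le C(H+\epsilon K).
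\end{equation}
In particular $\|n\|^2+\|v\|^2\le C(|H|+K)$. Hence $T<\infty$ implies $K(t)\to\infty$ as $t\to T$.

\begin{lemma}\textbf{(Virial identity \cite{MVIR})}\label{VIR}
Let $X(t,x)$ be a vector field such that $X$, $\partial_tX$ and the spatial derivatives of $X$ up to order three are continuous and bounded. Assume that $A=I-\nabla X$ is symmetric. Then every solution of \eqref{Z} satisfies
\begin{align*}
-\frac{d}{dt}\int X\cdot p={}&-2H+\int\Big(|v|^2+Av\cdot v-\tfrac12\tr A\,|v|^2\Big)\\
&+\int e_A(u,n)-\int\partial_tX\cdot p,
\end{align*}
where
$$
e_A(u,n)=2A\nabla u\cdot\nabla\bar u+\tr A\,\big(n\rho+\tfrac12n^2\big)-\tfrac12\rho\,\Delta\tr A .
$$
\end{lemma}
\begin{proof}
For smooth solutions, \eqref{Z} and $\operatorname{curl}v=0$ give
\begin{align*}
\partial_tj_k&=-2\partial_l\operatorname{Re}(\partial_k\bar u\,\partial_lu)+\tfrac12\partial_k\Delta\rho-\rho\,\partial_kn,\\
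\partial_t(nv_k)&=-\partial_l(v_kv_l)+\tfrac12\partial_k(|v|^2-n^2)-n\,\partial_k\rho .
\end{align*}
Add these, multiply by $X_k$ and integrate by parts. The identity matrix in $\nabla X=I-A$ contributes $2H-\|v\|^2$ to $\frac{d}{dt}\int X\cdot p$, and $A$ gives the remaining terms. The general case follows by approximation in the time-integrated identity, using Lemma \ref{LWP}. The right-hand side is continuous in $t$.
\end{proof}

The next two remarks describe the multiplier that we use from now on.

\begin{remark}\label{MULT}
For $c\in\R^2$ and $R>0$ set
$$
z=\frac{x-c}{R},\qquad s=(1+|z|^2)^{-1/2},\qquad X=Rsz,\qquad w=1-s^2 .
$$
The eigenvalues of $A=I-\nabla X$ are $1-s^3$ and $1-s$, and their difference is $sw$. Therefore
\begin{equation}\label{A1}
\tfrac12wI\le A\le\tfrac32wI,\qquad Av\cdot v-\tfrac12\tr A\,|v|^2\ge-\tfrac12w|v|^2 .
\end{equation}
We also have $|\Delta\tr A|\le CR^{-2}$ and
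\begin{equation}\label{A2}
w\le\frac{|x-c|^2}{R^2},\qquad|\nabla\sqrt w|\le\frac1R,\qquad|X|=R\sqrt w=|x-c|\sqrt{1-w}.
\end{equation}
If $c$ and $R$ depend on $t$, then
\begin{equation}\label{A3}
\partial_tX=-\dot c+A\dot c+\dot R\,w\,sz .
\end{equation}
\end{remark}

\begin{remark}\label{EXT}
Let $B$ be a ball, $u\in H^1$ and $m=\int_{B^C}|u|^2$. Then
\begin{equation}\label{SOB}
\int_{B^C}w|u|^4\le8m\int_{B^C}w|\nabla u|^2+2m^2R^{-2}.
\end{equation}
Indeed, let $f=\sqrt w|u|^2\in W^{1,1}$. From each $x\in B^C$ there start a horizontal and a vertical half-line contained in $B^C$. So, for almost every $x\in B^C$,
$$
f(x)^2\le\int(\mathbf 1_{B^C}|\partial_1f|)(\xi,x_2)\,d\xi\ \int(\mathbf 1_{B^C}|\partial_2f|)(x_1,\xi)\,d\xi .
$$
Integrating gives $\|f\|_{L^2(B^C)}\le\|\nabla f\|_{L^1(B^C)}$. By \eqref{A2}, the last norm is at most $2\sqrt m\,\|\sqrt w\nabla u\|_{L^2(B^C)}+m/R$.
\end{remark}

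\section{The localized virial estimate}

Throughout Sections 3 and 4, $\eta>0$ is a parameter smaller than a suitable absolute constant. The constants $C$ do not depend on $\eta$.

\subsection{Position and size of the cavity}
Consider the vector fields
$$
b_0(y)=yQ^2(y),\qquad b_k(y)=Q^2(y)e_k\quad(k=1,2),
$$
where $e_1,e_2$ is the standard basis. Let $g_k$ be the orthogonal projection of $b_k$ onto the curl-free fields of $L^2$. Each $g_k$ is nonzero, because $\dv b_k\neq0$. The $g_k$ are mutually orthogonal, by their parities in $y_1$ and $y_2$. Since $b_0$ is curl-free, $g_0=b_0$. We set
$$
a=\|g_0\|=\big\||y|Q^2\big\|.
$$

Gradients of test functions are dense in the curl-free fields. We fix $\psi_0,\psi_1,\psi_2\in C_c^\infty(\R^2)$ with $\|\nabla\psi_k-g_k\|\le\eta$. Next we fix $\Lambda\ge1$, and then $\delta>0$, such that
\begin{gather}
\int_{|y|>\Lambda}(1+|y|^2)\big(|\nabla Q|^2+Q^2+Q^4\big)\le\eta^3,\label{LAM}\\
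\Lambda^2\delta\le\eta^4,\qquad\delta\,\big\|(1+|y|)\nabla\psi_k\big\|\le\eta .\label{DEL}
\end{gather}
Given $\lambda>0$ and $c\in\R^2$, we write $x=c+\lambda y$ and
$$
\tilde u(y)=\lambda u(x),\qquad\tilde n(y)=\lambda^2n(x),\qquad\tilde v(y)=\lambda^2v(x).
$$
Note that $\|\tilde v\|=\lambda\|v\|$.

\begin{lemma}\label{MOD}
There exists $\kappa=\kappa(\eta)\in(0,\eta^2)$ such that on the open set
$$
\Cc=\{U\in\X:\ M<(1+\kappa)M_Q,\ H<\kappa K\}
$$
there are continuous functions $\lambda(U)>0$ and $c(U)\in\R^2$ with
\begin{equation}\label{CLOSE}
\min_\theta\|e^{i\theta}\tilde u-Q\|_{H^1}+\|\tilde n+Q^2\|+\lambda\|v\|+\lambda\|j\|_{L^1}\le\delta .
\end{equation}
In particular $\frac12M_Q\le\lambda^2K\le2M_Q$. While a solution stays in $\Cc$, the functions $\lambda$ and $c$ are $C^1$ in time, and $(m_0,m_1,m_2)=(\dot\lambda,\dot c_1,\dot c_2)$ satisfies
\begin{equation}\label{LAW}
m_k=-\frac{\langle\tilde v,b_k\rangle}{\|g_k\|^2}+O(\eta\lambda\|v\|),\qquad k=0,1,2 .
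\end{equation}
\end{lemma}
\begin{proof}
If $U\in\Cc$, then $K>0$ and $K-\frac12\|u\|^4_{L^4}\le H<\kappa K$. Take $\lambda_0=(M_Q/K)^{1/2}$. By Lemma \ref{GS}(ii) and \eqref{COER}, there is $x_0$ such that the left-hand side of \eqref{CLOSE}, computed with $(\lambda_0,x_0)$, tends to zero as $\kappa\to0$, uniformly in $U$.

We adjust this pair by imposing
\begin{equation}\label{ORT}
F_k(n,\lambda,c):=\int n(x)\psi_k\Big(\frac{x-c}{\lambda}\Big)dx+\int Q^2\psi_k=\langle\tilde n+Q^2,\psi_k\rangle=0
\end{equation}
for $k=0,1,2$. The map $F$ is smooth on $L^2\times(0,\infty)\times\R^2$. At $(-Q^2,1,0)$ it vanishes, and its Jacobian matrix in $(\lambda,c)$ has entries
\begin{equation}\label{JAC}
\langle b_l,\nabla\psi_k\rangle=\langle g_l,\nabla\psi_k\rangle=\|g_k\|^2\delta_{kl}+O(\eta).
\end{equation}
This matrix is invertible. We apply the implicit function theorem to $\lambda_0^2n(x_0+\lambda_0\cdot)$ and obtain $(\lambda,c)$ satisfying \eqref{ORT}. The left-hand side of \eqref{CLOSE} is still as small as we wish when $\kappa$ is small.

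If two pairs $(\lambda,c)$ and $(\lambda',c')$ both make $\|\tilde n+Q^2\|$ small, then $\lambda'/\lambda$ is close to $1$ and $(c'-c)/\lambda$ is close to $0$. If both also satisfy \eqref{ORT}, they coincide by the local uniqueness in the implicit function theorem. So $\lambda$ and $c$ are well defined and continuous on $\Cc$.

Along a solution we have $n\in C^1_tH^{-1}$. Thus $F(n(t),\lambda,c)$ is $C^1$ in $(t,\lambda,c)$, and $\lambda(t),c(t)$ are $C^1$. Differentiating \eqref{ORT} and using $\partial_tn=-\dv v$, we find
$$
\big\langle(\dot\lambda y+\dot c)\tilde n,\nabla\psi_k\big\rangle=\langle\tilde v,\nabla\psi_k\rangle .
$$
By \eqref{CLOSE}, \eqref{DEL} and \eqref{JAC}, the left-hand side is $-\|g_k\|^2m_k+O(\eta\sum_l|m_l|)$. Since $\tilde v$ is curl-free, the right-hand side is $\langle\tilde v,b_k\rangle+O(\eta\|\tilde v\|)$. This yields \eqref{LAW}.
\end{proof}

From \eqref{LAW} and \eqref{CLOSE} we have
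\begin{equation}\label{SLOW}
|\dot\lambda|+|\dot c|\le C\lambda\|v\|\le C\delta .
\end{equation}
The motion of the center will enter the virial identity through the quantity
$$
D=\dot c\cdot\PP-|\dot c|^2 .
$$

\begin{lemma}\label{DRIFT}
While a solution stays in $\Cc$,
$$
D\ge-C\eta\|v\|^2-C\eta^{-1}(\epsilon+\lambda^2H_+).
$$
\end{lemma}
\begin{proof}
By \eqref{CLOSE}, for $k=1,2$,
$$
\int nv_k\,dx=\lambda^{-2}\int\tilde n\tilde v_k\,dy=-\lambda^{-2}\langle\tilde v,b_k\rangle+O(\delta\lambda^{-1}\|v\|).
$$
The main term has the same sign as the main term of $\dot c_k$ in \eqref{LAW}. Hence $\dot c\cdot\int nv\ge-C\eta\|v\|^2$. On the other hand, \eqref{SLOW} gives
$$
|\dot c|\,\|j\|_{L^1}+|\dot c|^2\le\eta\|v\|^2+C\eta^{-1}\lambda^2\big(\|j\|_{L^1}^2+\|v\|^2\big).
$$
We conclude by \eqref{COER} and $\lambda^2K\le2M_Q$.
\end{proof}

\subsection{Estimates on the ball and on its complement}
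For $U\in\Cc$ and $R>0$, let $X$, $A$ and $w$ be as in Remark \ref{MULT}, with center $c=c(U)$. Let $B$ be the ball with center $c$ and radius $\Lambda\lambda$. We define
\begin{gather*}
Y=Y_R(U)=-\int X\cdot p,\\
G=\int\big(1-\tfrac12w\big)|v|^2+\frac14\int_{B^C}w\big(|\nabla u|^2+n^2\big).
\end{gather*}
The function $Y$ is continuous in $(R,U)\in(0,\infty)\times\Cc$, and $\|v\|^2\le2G$. From \eqref{LAM}, \eqref{DEL} and \eqref{CLOSE} we obtain
\begin{equation}\label{TAIL}
\int_{B^C}|u|^2\le4\eta^3,\qquad\big\||x-c|n\big\|_{L^2(B)}=\big\||y|\tilde n\big\|_{L^2(|y|\le\Lambda)}\le a+\eta ,
\end{equation}
as well as the rough bound
\begin{equation}\label{ROUGH}
|Y|\le R\big(\|j\|_{L^1}+\|n\|\|v\|\big)\le C\delta R\,(1+\lambda^{-2}).
\end{equation}

The key estimate concerns the term that contains the weighted nonlinearity.

\begin{lemma}\label{KEY}
For all $U\in\Cc$ and $R>0$,
$$
\int e_A(u,n)\ge\frac14\int_{B^C}w\big(|\nabla u|^2+n^2\big)-C\eta^3R^{-2}.
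$$
\end{lemma}
\begin{proof}
We start with the integral over $B$. Put $u_*=\lambda^{-1}Q(y)$ and $n_*=-u_*^2$. Then $(e^{it/\lambda^2}u_*,n_*,0)$, with $\lambda$ and $c$ frozen, solves \eqref{Z} and has $p=0$ and $H=0$. So Lemma \ref{VIR} gives
\begin{equation}\label{CANCEL}
\int_{\R^2}e_A(u_*,n_*)=0 .
\end{equation}
In the variable $y$,
$$
e_A(u,n)\,dx=\Big[\lambda^{-2}\Big(2A\nabla\tilde u\cdot\nabla\bar{\tilde u}+\tr A\big(\tilde n|\tilde u|^2+\tfrac12\tilde n^2\big)\Big)-\tfrac12|\tilde u|^2\Delta_x\tr A\Big]dy .
$$
By Remark \ref{MULT}, $\lambda^{-2}|A|\le C|y|^2R^{-2}$ and $|\Delta_x\tr A|\le CR^{-2}$. Thus \eqref{CLOSE}, the embedding $H^1\subset L^4$ and \eqref{LAM} imply
$$
\int_B|e_A(u,n)-e_A(u_*,n_*)|\le C\Lambda^2\delta R^{-2},\qquad\int_{B^C}|e_A(u_*,n_*)|\le C\eta^3R^{-2}.
$$
Together with \eqref{CANCEL} and \eqref{DEL}, this shows that $\big|\int_Be_A(u,n)\big|\le C\eta^3R^{-2}$.

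We turn to $B^C$. By \eqref{A1} and $n\rho+\frac12n^2\ge\frac14n^2-\rho^2$,
$$
e_A(u,n)\ge w|\nabla u|^2+\tfrac14wn^2-3w|u|^4-CR^{-2}|u|^2 .
$$
We integrate over $B^C$ and apply \eqref{SOB}, where $m\le4\eta^3$ by \eqref{TAIL}. We get
$$
\int_{B^C}e_A(u,n)\ge(1-96\eta^3)\int_{B^C}w|\nabla u|^2+\frac14\int_{B^C}wn^2-C\eta^3R^{-2}.
$$
Adding the two estimates proves the lemma.
\end{proof}

\begin{proposition}\label{MAIN}
Let $U(t)$ be a solution that stays in $\Cc$ on an interval. Let $R(t)$ be a $C^1$ function on this interval with
\begin{equation}\label{HYP}
\Lambda\lambda\le\eta R,\qquad|\dot R|\le\eta .
\end{equation}
Then $Y=Y_{R(t)}(U(t))$ satisfies
\begin{align}
\dot Y&\ge(1-C\eta)G-2H+D-\dot R^2-C\eta^3R^{-2},\label{Y1}\\
\dot Y&\ge(1-C\eta)G-2|H|-1-C\eta^3R^{-2},\label{Y2}\\
|Y|&\le(a+\eta)G^{1/2}+CRG+1+R.\label{Y3}
\end{align}
Moreover,
\begin{equation}\label{Y4}
|\dot\lambda|/\lambda\le(a^{-1}+C\eta)G^{1/2}.
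\end{equation}
\end{proposition}
\begin{proof}
Lemmas \ref{VIR} and \ref{KEY}, with \eqref{A1} and \eqref{A3}, yield
\begin{equation}\label{Y0}
\dot Y\ge G-2H+\dot c\cdot\PP-C\eta^3R^{-2}-C(|\dot c|+|\dot R|)\int w\big(|n||v|+|j|\big).
\end{equation}
We split the last integral between $B$ and $B^C$. On $B$ we have $\sqrt w\le\Lambda\lambda/R\le\eta$, and so $w\le\eta|x-c|/R$. Using \eqref{TAIL}, \eqref{CLOSE} and \eqref{DEL},
\begin{align*}
\int w|n||v|&\le\|v\|\big(\eta(a+\eta)R^{-1}+2G^{1/2}\big)\le CG+C\eta^2R^{-2},\\
\int w|j|&\le\eta\Lambda\delta R^{-1}+2\|u\|_{L^2(B^C)}G^{1/2}\le\eta^5R^{-1}+C\eta G^{1/2}.
\end{align*}
Since $|\dot c|+|\dot R|\le C\eta$, the last term of \eqref{Y0} has size at most
$$
C\eta G+C\eta^3R^{-2}+|\dot c|^2+\dot R^2 .
$$
This proves \eqref{Y1}. On $\Cc$ we have $\epsilon+\lambda^2H_+\le C\kappa\le C\eta^2$, so \eqref{Y2} follows from \eqref{Y1} and Lemma \ref{DRIFT}.

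For \eqref{Y3} we use the two expressions for $|X|$ in \eqref{A2}, one on each region:
\begin{align*}
\int_B|X||p|&\le\Lambda\lambda\|j\|_{L^1}+\big\||x-c|n\big\|_{L^2(B)}\big\|\sqrt{1-w}\,v\big\|\le1+(a+\eta)G^{1/2},\\
\int_{B^C}|X||p|&\le R\int_{B^C}\sqrt w\big(|u||\nabla u|+|n||v|\big)\le R+CRG .
\end{align*}

Finally, \eqref{LAM} gives $\lambda^{-1}|\langle\tilde v,b_0\rangle|\le a\|v\|_{L^2(B)}+\eta\|v\|$. As $w\le\eta^2$ on $B$, we have $\|v\|_{L^2(B)}\le(1+\eta)G^{1/2}$. Inserting these bounds in \eqref{LAW} with $k=0$, we obtain \eqref{Y4}.
\end{proof}

\section{Finite time blow-up}

\subsection{A blow-up criterion}
We now let the radius shrink to zero at a time $t_1$. For $t<t_1$ set
\begin{equation}\label{SHR}
\ell=t_1-t,\qquad R=\eta\ell,\qquad h=\ell\,Y_R(U(t)),\qquad g=\ell^2G .
\end{equation}
Suppose that $U(t)\in\Cc$ and $\Lambda\lambda\le\eta R$ on an interval. Since $\ell\dot h=\ell^2\dot Y-h$, inequality \eqref{Y2} becomes
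\begin{equation}\label{H1}
\ell\dot h\ge(1-C\eta)g-h-C\eta-(2|H|+1)\ell^2 .
\end{equation}
From \eqref{Y3} and $(a+\eta)\sqrt g\le\frac12(a+\eta)^2+\frac12g$ we get
$$
h\le\tfrac12a^2+C\eta+\big(\tfrac12+C\eta\big)g+\ell+\ell^2 .
$$
We use this to eliminate $g$ from \eqref{H1}. When $h\ge0$, the result is
\begin{equation}\label{H2}
\ell\dot h\ge(1-C\eta)h-a^2-C\eta-3(1+|H|)(\ell+\ell^2).
\end{equation}
Define
$$
h_*(\tau,H)=a^2+C_1\eta+\kappa^{-2}(1+|H|)(\tau+\tau^2).
$$
We fix the absolute constant $C_1$ so large that the right-hand side of \eqref{H2} is positive whenever $\ell\le\tau$ and $h\ge h_*(\tau,H)$.

\begin{proposition}\label{CRIT}
Let $0\le t_0<T$ and $\tau>0$. Assume that $U(t_0)\in\Cc$ and
\begin{equation}\label{COND}
\tau\,Y_{\eta\tau}(U(t_0))>h_*(\tau,H).
\end{equation}
Then $T\le t_0+\tau$, and $U(t)\in\Cc$ for all $t\in[t_0,T)$.
\end{proposition}
\begin{proof}
We use \eqref{SHR} with $t_1=t_0+\tau$, and write $h_*=h_*(\tau,H)$. Let $[t_0,t_2)$ be the largest subinterval of $[t_0,\min\{T,t_1\})$ starting at $t_0$ on which $U(t)\in\Cc$ and $h>h_*$. On this interval, \eqref{ROUGH} gives
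$$
a^2+\kappa^{-2}(1+|H|)\ell^2\le h\le C\eta\delta\,\ell^2(1+\lambda^{-2}).
$$
As $C\eta\delta\le1$, we deduce
$$
\lambda^2\le C\eta\delta\,\ell^2\qquad\text{and}\qquad|H|\le\kappa^2\lambda^{-2}\le\tfrac12\kappa K .
$$
By \eqref{DEL}, the first bound implies $\Lambda^2\lambda^2\le C\eta^5\ell^2\le\eta^2R^2$. Hence \eqref{H2} applies, and $h$ is increasing on $[t_0,t_2)$.

Suppose that $t_2<\min\{T,t_1\}$. Then $|H|\le\frac12\kappa K(t_2)$, and $K(t_2)>0$ because the mass is not zero. So $U(t_2)\in\Cc$ and $h(t_2)\ge h(t_0)>h_*$, which contradicts the maximality of $t_2$. Therefore $t_2=\min\{T,t_1\}$.

If $T>t_1$, then $\|p(t)\|_{L^1}$ is bounded on $[t_0,t_1]$, and $h\le\eta\ell^2\|p\|_{L^1}\to0$ as $t\to t_1$. This is incompatible with $h>h_*$. Thus $T\le t_1$.
\end{proof}

\subsection{Stability and rate}
In Theorems \ref{STAB} and \ref{NEG} we take $\eta$ to be a small absolute constant and $\kappa_0=\kappa(\eta)$. The point of the next proof is that every blow-up solution eventually satisfies the open condition \eqref{COND}.

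\begin{proof}[\bf Proof of Theorem \ref{STAB}]
Let $U_0\in\mathcal B$. Since $K(t)\to\infty$, there is $t_*<T$ such that $U(t)\in\Cc$ on $[t_*,T)$, and $\lambda(t)\to0$ as $t\to T$. By \eqref{SLOW} we have $|\dot c|\le1$, so $c(t)$ has a limit $x_*$. The ball $B$ shrinks to $x_*$ and, by \eqref{CLOSE} and \eqref{LAM}, carries mass at least $\frac34M_Q$. This gives \eqref{POINT}. No other point has this property, because $M<\frac32M_Q$.

Fix $\tau>0$ and take the constant radius $R=\eta\tau$. Increasing $t_*$, we may assume that \eqref{HYP} holds on $[t_*,T)$. By \eqref{Y4},
$$
\log\frac{\lambda(t_*)}{\lambda(t)}\le C\int_{t_*}^t(1+G)\,dt' ,
$$
and the left-hand side tends to infinity. Hence $\int_{t_*}^TG\,dt=\infty$. Now \eqref{Y2} shows that $Y_R(U(t))\to+\infty$ as $t\to T$. We can therefore pick $t_0\in[t_*,T)$, with $t_0>T-\tau$, at which \eqref{COND} holds.

Let $U_0'$ be close to $U_0$, with solution $U'$ and time of existence $T'$. By Lemma \ref{LWP}, $T'>t_0$ and $U'(t_0)$ is close to $U(t_0)$. The set $\Cc$ is open and both sides of \eqref{COND} are continuous on it. So Proposition \ref{CRIT} applies to $U'$ and gives $t_0<T'\le t_0+\tau$. Thus $U_0'\in\mathcal B$ and $|T'-T|\le\tau$.

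The same proposition shows that $U'(t)\in\Cc$ on $[t_0,T')$. By \eqref{SLOW}, the blow-up point $x_*'$ of $U'$ satisfies
$$
|x_*'-x_*|\le|c(U'(t_0))-c(U(t_0))|+2\tau\le3\tau
$$
if $U_0'$ is close enough to $U_0$. Since $\tau$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{RATE}]
Let $\eta$ be small in terms of $\gamma$, and put $\kappa_\gamma=\min\{\kappa_0,\kappa(\eta)\}$. For $t$ near $T$ we have $U(t)\in\Cc$, and $\lambda(t)\to0$. Integrating \eqref{SLOW} from $t$ to $T$ gives
$$
\lambda(t)\le C\delta(T-t).
$$
Since $\lambda^2K\ge\frac12M_Q$, this is the lower bound.

For the upper bound we use \eqref{SHR} with $t_1=T$. The last inequality and \eqref{DEL} show that \eqref{HYP} holds. By Proposition \ref{CRIT}, condition \eqref{COND} fails at time $t$ for every $\tau<T-t$. Letting $\tau\to T-t$, we find $h(t)\le h_*(T-t,H)$. Hence
\begin{equation}\label{HUP}
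h(t)\le a^2+C\eta\qquad\text{for $t$ near }T .
\end{equation}

Let $\sigma=-\log(T-t)$, so that $\ell\dot h=dh/d\sigma$. Fix a large $\sigma_0$. Integrating \eqref{H1} and using \eqref{HUP}, we obtain
$$
\int_{\sigma_0}^\sigma g\,d\sigma'\le(a^2+C\eta)(\sigma-\sigma_0)+C_U,
$$
where $C_U$ denotes constants that depend on the solution but not on $\sigma$. Finally, \eqref{Y4} and $\sqrt g\le\frac a2+\frac g{2a}$ yield
$$
\log\frac1\lambda\le C_U+(a^{-1}+C\eta)\int_{\sigma_0}^\sigma\sqrt g\,d\sigma'\le C_U+(1+C\eta)\sigma .
$$
Thus $\|\nabla u(t)\|\le C_U(T-t)^{-1-C\eta}$, and it suffices to take $C\eta<\gamma$.
\end{proof}

\subsection{Negative energy}

\begin{proof}[\bf Proof of Theorem \ref{NEG}]
The map $(u,n,v)(t)\mapsto(\bar u,n,-v)(-t)$ preserves \eqref{Z}, $M$ and $H$, so we only consider positive times. Assume that $T=\infty$.

Since $H<0$, the solution stays in $\Cc$. By \eqref{COER} we have $|H|\le\epsilon K$, and so $\lambda^2|H|\le1$. Hence the constant radius $R=\Lambda\eta^{-1}|H|^{-1/2}$ satisfies \eqref{HYP} for all $t\ge0$, and \eqref{Y1} gives
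$$
\dot Y\ge\tfrac34G+\tfrac74|H|+D .
$$
Consequently,
\begin{equation}\label{MONO}
\dot Y\ge\tfrac12G+|H|\qquad\text{whenever}\quad D\ge-\tfrac14G-\tfrac34|H| .
\end{equation}
On the other hand, Proposition \ref{CRIT} with $\tau=R/\eta$ and the assumption $T=\infty$ imply
\begin{equation}\label{BDD}
\sup_{t\ge0}Y(t)\le\tau^{-1}h_*(\tau,H)<\infty .
\end{equation}

(i) Lemma \ref{DRIFT} gives $D\ge-C\eta G-C\eta^{-1}\epsilon$. Recall that $\eta$ is a fixed small constant and that $|H|\ge C_0M_Q\epsilon$. If $C_0$ is large enough, the condition in \eqref{MONO} holds for all $t$. Then $Y(t)\to+\infty$, contrary to \eqref{BDD}. So $T<\infty$.

(ii) By \eqref{SLOW} we have $D\ge-C\lambda|\PP|G^{1/2}-C\lambda^2G$. Hence there is $\lambda_1\in(0,\lambda(0))$, depending only on $H$, $\PP$ and $\lambda(0)$, such that the condition in \eqref{MONO} holds when $\lambda\le\lambda_1$.

Let $t$ be a time with $\lambda(t)<\lambda_1$, and let $t_0<t$ be the last time at which $\lambda=\lambda_1$. By \eqref{ROUGH}, $|Y(t_0)|\le CR(1+\lambda_1^{-2})$. Integrating \eqref{MONO} over $[t_0,t]$ and using \eqref{BDD}, we bound $\int_{t_0}^t(G+|H|)\,dt'$ independently of $t$. It follows from \eqref{Y4} that
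$$
\log\frac{\lambda_1}{\lambda(t)}\le C\int_{t_0}^t(1+G)\,dt'
$$
is bounded independently of $t$ as well. Thus $\lambda$ is bounded below and $K$ is bounded above. By \eqref{COER}, the solution is bounded in $\X$.
\end{proof}

\end{document}
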